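\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{qst}{\bf Question}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\N{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\xg{x_G}
\def\eps{\varepsilon}
\def\om{\omega}
\def\numax{\nu_{\max}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lyap}{Lyap}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Semi-conjugacies and equilibrium states in the hybrid space]{Degenerating endomorphisms of the projective space: semi-conjugacies and equilibrium states in the hybrid space}
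\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Favre proved that, in a meromorphic family of endomorphisms of $\PP^k_\C$, the measures of maximal entropy converge weakly in the hybrid space to the non-Archimedean equilibrium measure. We prove that the non-Archimedean system is a measurable factor of the nearby complex systems, through semi-conjugacies that converge to the identity. We also prove that the pressure, the equilibrium state and the sum of its Lyapunov exponents have non-Archimedean limits for every regular weight of oscillation less than $\log d$, where $d$ is the degree. The bound $\log d$ is optimal. The results hold in all dimensions, and for degenerating sequences as well as for families.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper is about the way a degenerating complex dynamical system approaches its non-Archimedean limit. Let $\{R_t\}_{t\in\D^*}$ be a holomorphic family of endomorphisms of $\PP^k_\C$ of degree $d\ge2$, meromorphic at the origin. Fix $r\in(0,1)$ and give $K=\C((t))$ the $t$-adic norm with $|t|=r$. The family defines an endomorphism $\cR$ of the Berkovich space $\PP^{k,\mathrm{an}}_K$. The hybrid space of Berkovich and Boucksom--Jonsson \cite{BJ} is a compact space $X$ over the disk $\{|t|\le r\}$, with fibers $X_t=\PP^k_\C$ for $t\neq0$ and $X_0=\PP^{k,\mathrm{an}}_K$.

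Let $\mu_t$ be the measure of maximal entropy of $R_t$, seen on $X_t$. Let $\mu_\cR=\lim d^{-kn}(\cR^n)^*\delta_{\xg}$ be the measure of Chambert-Loir \cite{CL}, where $\xg$ is the Gauss point. The main theorem of Favre \cite{Fa} states that $\mu_t\to\mu_\cR$ weakly in $X$ as $t\to0$.

This theorem has been extended in several ways. For $k=1$, Poineau \cite{Po2} allows a general Berkovich base, and Favre and Gong \cite{FG} treat degenerating sequences. Still for $k=1$, Okuyama \cite{Ok} shows that the hybrid limit theorem is equivalent to the limit theorem of DeMarco and Faber \cite{DF}. Pille-Schneider \cite{PS} and Boucksom \cite{Bo} study the hybrid continuity of general Monge-Amp\`ere measures. These results enlarge the class of families, and their conclusion remains the weak convergence of measures given by potential theory. We strengthen the conclusion, and we extend it to a much larger class of invariant measures.

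Weak convergence only compares pieces of orbits of bounded length. Our first result compares entire orbits.

\begin{Theorem}\label{thm:A}
For all small $t\ne0$ there is a Borel map $h_t:X_t\to X_0$ such that
\[
h_t\circ R_t=\cR\circ h_t\quad\mu_t\text{-a.e.},\qquad (h_t)_*\mu_t=\mu_\cR,
\]
and such that, for every continuous function $g$ on $X$,
\[
\lim_{t\to0}\int|g\circ h_t-g|\,d\mu_t=0 .
\]
The maps $h_t$ can be chosen to be isomorphisms of measured dynamical systems if and only if the local degree of $\cR$ equals $1$ at $\mu_\cR$-almost every point.
\end{Theorem}

Removing the absolute value gives Favre's theorem. By the ergodic theorem, the integral above is also the average of $|g(\cR^nh_t(x))-g(R_t^nx)|$ over all $n\ge0$, for $\mu_t$-a.e.\ $x$. So a typical complex orbit follows one non-Archimedean orbit forever, outside a set of times of small density.

We turn to other invariant measures. Let $\Phi$ be a continuous function on $X$, which we call a weight. For $t\neq0$ the pressure is
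\[
\cP_t(\Phi)=\sup\Big\{h(m)+\int\Phi\,dm\Big\},
\]
where $m$ ranges over the $R_t$-invariant probability measures on $X_t$ and $h$ is the entropy. A maximizer is an equilibrium state. On the central fiber we write $S_n\Phi=\sum_{i<n}\Phi\circ\cR^i$ and
\[
Z_n(\Phi)=\int e^{S_n\Phi}\,d\big((\cR^n)^*\delta_{\xg}\big),\qquad \cP_0(\Phi)=\limsup_{n\to\infty}\frac1n\log Z_n(\Phi).
\]
Our only dynamical assumption is
\begin{equation}\label{eq:gap}\tag{$*$}
\cP_0(\Phi)>\max_{X_0}\Phi+(k-1)\log d .
\end{equation}
It holds as soon as $\max_{X_0}\Phi-\min_{X_0}\Phi<\log d$. \emph{Regular} weights are defined in \S\ref{sec:gauge} by a logarithmic modulus of continuity. They include the model functions of \cite{Fa}, and they are dense among continuous functions.

\begin{Theorem}\label{thm:B}
Let $\Phi$ be a weight satisfying \eqref{eq:gap}. Then $\cP_t(\Phi)\to\cP_0(\Phi)$ as $t\to0$. If $\Phi$ is regular, the following also hold.
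\begin{enumerate}
\item The measures
\[
\frac1{nZ_n(\Phi)}\sum_{i<n}(\cR^i)_*\big(e^{S_n\Phi}\,(\cR^n)^*\delta_{\xg}\big)
\]
converge to an $\cR$-invariant probability measure $\mu_{0,\Phi}$.
\item For small $t\ne0$ there is a unique equilibrium state $\mu_{t,\Phi}$ on $X_t$, and $\mu_{t,\Phi}\to\mu_{0,\Phi}$ weakly in $X$.
\item There are $(R_t\times\cR)$-invariant probability measures $m_t$ on $X_t\times X_0$, with marginals $\mu_{t,\Phi}$ and $\mu_{0,\Phi}$, such that $\int|g(x)-g(y)|\,dm_t(x,y)\to0$ for every continuous function $g$ on $X$.
\end{enumerate}
\end{Theorem}

Favre's theorem is the case $\Phi=0$ of (2). The range of weights is optimal for every $k$ and $d$ (\S\ref{sec:sharp}). At oscillation exactly $\log d$ the equilibrium states may have no limit, and beyond it the pressure need not converge to $\cP_0(\Phi)$.

For a single endomorphism satisfying a genericity condition, equilibrium states were constructed by Urba\'nski and Zdunik \cite{UZ} and by Bianchi and Dinh \cite{BiD}. The bound $\log d$ and our modulus of continuity are those of \cite{BiD}. The point of Theorem~\ref{thm:B} is the passage to the limit. It requires estimates that are uniform in $t$, so we construct the equilibrium states again in a way that provides them.

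Favre's estimate of the Lyapunov exponent extends as well. Set $\Lyap(R_t,\Phi)=\int\log\|\det dR_t\|\,d\mu_{t,\Phi}$, and define $\Lyap(\cR,\Phi)$ in the same way (see \eqref{eq:jac}).

\begin{Theorem}\label{thm:C}
If $\Phi$ is regular and satisfies \eqref{eq:gap}, then $\Lyap(\cR,\Phi)$ is finite and
\[
\Lyap(R_t,\Phi)=\frac{\Lyap(\cR,\Phi)}{|\log r|}\,\log|t|^{-1}+o(\log|t|^{-1}).
\]
\end{Theorem}

All three theorems remain true for arbitrary degenerating sequences, in the spaces of Favre and Gong (Theorem~\ref{thm:seq}).

\smallskip

The proofs use the geometric coding trees of Przytycki, Urba\'nski and Zdunik \cite{PUZ}, which Dupont extended to $\PP^k_\C$ \cite{Du1,Du3}. The main new estimate is Proposition~\ref{prop:tree}. It bounds the energy of a well chosen tree by the product of two terms. One is a Dirichlet integral, which is $O(1/\log|t|^{-1})$ for the functions defining the hybrid topology. The other is the logarithm of the largest Jacobian, which is $O(\log|t|^{-1})$. The product stays bounded, so the trees have a limit which codes $\cR$ (\S\ref{sec:trees}). All the systems are then factors of one shift. In \S\ref{sec:shift} we show that the resulting Gibbs measures on the shift vary continuously for Ornstein's distance. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in \S\ref{sec:equil}, and Theorem~\ref{thm:A} in \S\ref{sec:factor}.

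\medskip
\noindent{\bf Notation.} We put $D=d^k$ and $A=\{1,\dots,D\}$. The set of finite words is $A^*$, the length of $w$ is $|w|$, and $w^-$ is $w$ without its last letter. The shift on $\Sigma=A^\N$ is $\sigma$, the uniform Bernoulli measure is $\numax$, and $\om|n$ is the prefix of length $n$ of $\om=\om_1\om_2\cdots$. The Fubini-Study probability measure is $\vol$. The letter $C$ denotes a constant that may change from line to line.

\section{The hybrid space}\label{sec:hybrid}

\subsection{The general setup}
Let $\cA=\mathcal O(\D)[t^{-1}]$, a dense subring of $K$. The family is given by a tuple $F=(F_0,\dots,F_k)$ of homogeneous polynomials of degree $d$ over $\cA$, whose resultant is a unit of $\cA$. Put $\eps(t)=\log r/\log|t|\in(0,1]$. For a homogeneous $P\in\cA[z_0,\dots,z_k]$ of degree $m$, define
\[
u_P=\Big(\frac{|P_t(z)|}{\|z\|^m}\Big)^{\eps(t)}\ \text{ on }X_t,\qquad u_P=\frac{|P(z)|}{\|z\|^m}\ \text{ on }X_0 .
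\]
The norm is Euclidean on $X_t$ and is the maximum norm on $X_0$. By the construction of $X$ (see \cite[\S1]{Fa}), the functions $u_P$ are continuous and separate points. By the Stone-Weierstrass theorem they generate a dense subalgebra of $\mathcal C^0(X)$.

Define $u_F$ in the same way from $\|F(z)\|/\|z\|^d$. It is continuous and positive. The maps $R_t$ and $\cR$ form a map $R:X\to X$, which is continuous because $u_P\circ R=u_{P\circ F}/u_F^m$. If $J$ is the Jacobian determinant of $F$, then
\begin{equation}\label{eq:jac}
\|\det dR_t\|^{\eps(t)}=d^{-\eps(t)}\,u_J\,u_F^{-k-1}\ \text{ on }X_t,\qquad \|\det d\cR\|:=u_J\,u_F^{-k-1}\ \text{ on }X_0 .
\end{equation}
Since $X$ is compact, it follows that
\begin{equation}\label{eq:Lambda}
R_t^*\vol\le\Lambda_t\vol,\qquad\text{with}\quad\eps(t)\log\Lambda_t\le C .
\end{equation}

We write $R^*\delta_y=\sum_{R(x)=y}\deg(x)\,\delta_x$. The local degree $\deg(x)$ is the dimension, over the complete residue field of $y$, of the local ring at $x$ of the fiber over $y$. This measure has mass $D$. It depends continuously on $y$ within each $X_t$, including $X_0$, because the maps are finite and flat. We have $R_t^*\mu_t=D\mu_t$ and $\cR^*\mu_\cR=D\mu_\cR$, see \cite{BD2,CL}.

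Finally, recall the standard uniform integrability bound for complex homogeneous polynomials of degree $m\ge1$:
\begin{equation}\label{eq:skoda}
\int\big(|P(z)|/\|z\|^m\big)^{-1/m}\,d\vol\le C(k,m)\,\|P\|^{-1/m}.
\end{equation}
Here $\|P\|$ is the largest modulus of a coefficient. For $P$ over $\cA$ we have $\|P_t\|^{\eps(t)}\to u_P(\xg)$.

\subsection{Gauges and regular weights}\label{sec:gauge}
The space $X$ is not metrizable, so we work with a family of pseudo-distances.

\begin{definition}
A \emph{gauge} is a pseudo-distance on $X$ of the form
\[
\rho(x,y)=\Big(\sum_{i\ge1}c_i\,|u_{P_i}(x)-u_{P_i}(y)|^2\Big)^{1/2},
\]
where $c_i>0$ and $\sum_ic_i(1+\deg P_i)\max u_{P_i}^2<\infty$. A weight $\Phi$ is \emph{regular} if there are a gauge $\rho$ and constants $C>0$, $q>2$ such that
\[
|\Phi(x)-\Phi(y)|\le C\big(\log(2+1/\rho(x,y))\big)^{-q}
\]
whenever $x$ and $y$ lie in the same fiber.
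\end{definition}

Gauges are continuous on $X\times X$. Any countable family of polynomials occurs in some gauge, and finitely many gauges are dominated by a single one. Hence every continuous function is uniformly continuous for some gauge. A gauge involving all linear forms over $\mathbb Q(i)$ is a distance on each complex fiber.

\subsection{The orbit of the Gauss point}
Let $Y_0\subset X_0$ be the grand orbit of $\xg$ under $\cR$, and let $Y$ be its closure. The set $Y_0$ is countable, and no non-zero polynomial over $K$ vanishes at a point of $Y_0$. Facts close to (2) and (3) below appear in \cite{Po1,Po2}.

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item The measure $\vol$ on $X_t$ tends to $\delta_{\xg}$ as $t\to0$.
\item Some gauge is a distance on $Y$.
\item The map $x\mapsto R^*\delta_x$ on $X$ is continuous at every point of $Y_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
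(1) By \eqref{eq:skoda} and the bound $|P_t(z)|\le C\|P_t\|\,\|z\|^m$, each $u_P$ tends in measure to the constant $u_P(\xg)$. The same is then true of polynomials in the $u_P$, hence of all continuous functions.

(2) The field $K$ is spherically complete. So for each $y\in Y_0$ and each $m$, the norm $P\mapsto u_P(y)$ on forms of degree $m$ has an orthogonal basis \cite[Chapter~2]{BGR}. The coefficients of all these bases lie in a closed subfield $K_0$ with a countable dense subset.

Let $P$ be a form over $K$ and let $\alpha<1$. The $K_0$-span of the coefficients of $P$ has a basis $(a_i)$ such that $|\sum a_ix_i|\ge\alpha\max|a_ix_i|$ for all $x_i\in K_0$ (loc.\ cit.). Write $P=\sum a_iP_i$ with $P_i$ over $K_0$. Expanding the $P_i$ in the orthogonal bases gives
\[
\alpha\max_i|a_i|u_{P_i}\le u_P\le\max_i|a_i|u_{P_i}
\]
on $Y_0$, hence on $Y$. So forms over $K_0$ separate the points of $Y$. They can be approximated by countably many forms over $\cA$, which give the gauge.

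(3) For $P$ of degree $m$, let $NP(z)=\prod_{F(z')=z}P(z')$ be its norm under the finite flat self-map $F$ of the affine $(k+1)$-space over $\cA$. It is a form of degree $mD$ over $\cA$. In every fiber,
\begin{equation}\label{eq:norm}
u_{NP}(y)=\prod_{R(x)=y}\big(u_P(x)^d\,u_F(x)^{-m}\big)^{\deg(x)} .
\end{equation}
Take a net converging to $y\in Y_0$ along which the $D$ preimages converge, say to $y_1,\dots,y_D\in\cR^{-1}(y)$. By \eqref{eq:norm}, the measures $\sum_a\delta_{y_a}$ and $\cR^*\delta_y$ give the same integral to $\log|P/Q|$, for all non-zero forms $P,Q$ of equal degree. By density, $P$ and $Q$ may be taken over $K$. The points of $\cR^{-1}(y)$ are pairwise inequivalent absolute values on the function field of $\PP^k_K$. Weak approximation now shows that the two measures are equal.
\end{proof}

All our limit measures will be carried by the compact metrizable set $Y$. A single gauge then suffices to test convergence to the diagonal.

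\begin{lemma}\label{lem:diag}
Let $\rho$ be a gauge that is a distance on $Y$. Let $m_t$ be probability measures on $X_t\times Y$ whose first marginals converge to a measure carried by $Y$. If $\int\rho\,dm_t\to0$, then $\int|g(x)-g(y)|\,dm_t\to0$ for all $g\in\mathcal C^0(X)$.
\end{lemma}

\begin{proof}
A cluster value of $(m_t)$ is supported in $(Y\times Y)\cap\{\rho=0\}$, which lies in the diagonal.
\end{proof}

\section{Coding trees}\label{sec:trees}

A \emph{tree} rooted at $z$ is a family $(z_w)_{w\in A^*}$ with $z_\emptyset=z$ and $\sum_{a\in A}\delta_{z_{aw}}=R^*\delta_{z_w}$ for all $w$. The dynamics erases the first letter. We look for trees in which erasing the last letter usually moves the point very little.

\subsection{A length-area estimate}
In this subsection $f$ is a single endomorphism of $\PP^k_\C$ of degree $d$, and $f^*\vol\le\Lambda\vol$. Note that $\Lambda\ge D\ge2$. As in \cite{BD2}, we use the fact that the preimage of a line under $f^n$ has degree at most $d^{(k-1)n}$. The series $\Gamma$ below is modelled on the series of currents in \cite{BiD}.

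\begin{proposition}\label{prop:tree}
Let $\kappa_0>d^{k-1}$. Let $U=(U_i)$ be a countable family of real functions, where $U_i$ is smooth outside a hypersurface $H_i$. Suppose that
\[
\sum_i\int_VdU_i\wedge d^cU_i\le E\deg V
\]
for every algebraic curve $V$ with no component in any $H_i$. Then every $z$ outside a set of volume at most $1/4$ is the root of a tree that avoids the critical set and the $H_i$, and satisfies
\[
\sum_{w\neq\emptyset}\kappa_0^{-|w|}\,\|U(z_w)-U(z_{w^-})\|_{\ell^2}^2\le C(k,d,\kappa_0)\,E\log\Lambda .
\]
\end{proposition}

\begin{proof}
Let $H$ be the union of the $H_i$, the critical set, and all their forward images. It is a countable union of hypersurfaces. For a tangent vector $v$ at $x\notin H$, put
\[
\Gamma(v)=\sum_{n\ge0}\kappa_0^{-n}\sum_\iota\sum_i|d(U_i\circ\iota)(v)|^2,
\]
where $\iota$ runs over the $D^n$ local inverse branches of $f^n$ at $x$.

Scale the Fubini-Study metric so that lines are unit spheres. Let $L$ be a line not contained in $H$, so that $L\cap H$ is countable. Let $\Gamma_L$ be the trace of $\Gamma$ on the tangent planes of $L$. The Dirichlet integral is conformally invariant, so the assumption applied to the curves $f^{-n}(L)$ gives
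\begin{equation}\label{eq:area}
\int_L\Gamma_L\le CE\sum_n\kappa_0^{-n}d^{(k-1)n}\le CE .
\end{equation}

Fix $x\notin H$. For almost every $o$, the minimizing geodesic $[x,o]$ avoids $H$, since it lies in a line through $x$. Let $\ell(x)$ be the mean over $o$ of its length for the metric $\Gamma$. In polar coordinates at $x$, the direction $v$ of $o$ is uniform and independent of its distance. The distance exceeds $s$ with probability $1-\sin^{2k}(s/2)\le k\cos^2(s/2)$. Writing $\gamma_v$ for the geodesic of direction $v$, we get
\[
\ell(x)\le k\int_0^\pi\mathbb E_v\Big[\Gamma(\gamma_v'(s))^{1/2}\Big]\cos^2(s/2)\,ds .
\]
Split this as $\ell_1(x)+\ell_2(x)$, corresponding to $s\le1/\Lambda$ and $s\ge1/\Lambda$.

To bound $\ell_2$, condition on the line spanned by $v$. Its area element is $\sin s\,ds\,d\vartheta$. The Cauchy-Schwarz inequality and \eqref{eq:area} give
\[
\ell_2(x)^2\le CE\int_{1/\Lambda}^\pi\frac{\cos^4(s/2)}{\sin s}\,ds\le CE\log\Lambda .
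\]
To bound $\ell_1$, we average over $x$. The Liouville measure of $\PP^k_\C$ is the average of the Liouville measures of the lines. So by \eqref{eq:area} the mean of $\Gamma^{1/2}$ over the unit tangent bundle is at most $C\sqrt E$. The geodesic flow preserves this measure, hence $\int\ell_1\,d\vol\le C\sqrt E/\Lambda$. Since $f^*\vol\le\Lambda\vol$, we conclude that
\[
\int\Big(\ell(z)+\sum_{f(x)=z}\ell(x)\Big)\,d\vol(z)=\int\ell\,d(\vol+f^*\vol)\le C\sqrt{E\log\Lambda}.
\]

By Markov's inequality, the following holds for all $z$ outside a set of volume at most $1/4$. The point $z$ is not in $H$, and if $z_1,\dots,z_D$ are its preimages, there is a point $o$ such that each path $\gamma_a=[z,o]\cup[o,z_a]$ avoids $H$ and has $\Gamma$-length at most $C\sqrt{E\log\Lambda}$.

Define $z_{wa}$ inductively as the endpoint of the lift of $\gamma_a$ under $f^{|w|}$ that starts at $z_w$. By uniqueness of lifts, $w\mapsto z_w$ is a bijection from $A^n$ to $f^{-n}(z)$, and $f(z_{aw})=z_w$. So $(z_w)$ is a tree. For each $a$, Minkowski's inequality bounds
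\[
\Big(\sum_{w\in A^*}\kappa_0^{-|w|}\,\|U(z_{wa})-U(z_w)\|^2\Big)^{1/2}
\]
by the $\Gamma$-length of $\gamma_a$. Summing the squares over $a$ completes the proof.
\end{proof}

The next lemma estimates the constant $E$. We normalize $dd^c\log|z|=\delta_0$.

\begin{lemma}\label{lem:dirichlet}
Let $P$ be a complex form of degree $m$, let $v=\log(|P(z)|/\|z\|^m)$, and let $\chi$ be smooth on $(-\infty,\max v]$. If $P$ vanishes identically on no component of the curve $V$, then
\[
\int_Vd\chi(v)\wedge d^c\chi(v)\le m\deg V\int_{-\infty}^{\max v}\chi'(s)^2\,ds .
\]
\end{lemma}

\begin{proof}
Work on the normalization of $V$. There $dd^cv$ is the divisor of $P$ minus a non-negative form. For a regular value $s$, Stokes' formula gives $\int_{\{v=s\}}d^cv=dd^cv(\{v<s\})\le m\deg V$. Apply the coarea formula.
\end{proof}

\subsection{Degeneration of trees}\label{sec:degtrees}
Fix a sequence $t_j\to0$ and a non-principal ultrafilter $\mathfrak u$ on $\N$. Limits in $j$ are taken along $\mathfrak u$, and statements about finite $j$ are meant for $j$ in some element of $\mathfrak u$. To prove a convergence as $t\to0$, it is enough to prove it for each such choice.

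Fix also a gauge $\rho$ that is a distance on $Y$ and on the complex fibers, a number $\kappa>d^{k-1}$, and a form $Q$ over $\cA$ that is divisible by $J$ and non-zero over $K$.

Given a set $B$ of non-empty words, and a finite or infinite word $\om$, let $b(\om)\in[0,\infty]$ be the supremum of the lengths of the prefixes of $\om$ that lie in $B$. We write $b_j$ when $B=B_j$.

\begin{theorem}\label{thm:trees}
There are constants $C,\beta>0$, trees $(z^j_w)$ in $X_{t_j}$ avoiding the critical set, a tree $(z^\infty_w)$ rooted at $\xg$, and sets $B_j$ of non-empty words, such that the following hold for $j$ finite or infinite.
\begin{enumerate}
\item $\#(B_j\cap A^n)\le C\kappa^n$ for all $n$.
\item $\rho(z^j_w,z^j_{w^-})\le e^{-\beta|w|}$ for all non-empty $w\notin B_j$.
\item If $b_j(\om)<\infty$, then $\pi_j(\om)=\lim_nz^j_{\om|n}$ exists, and $-\log u_Q(\pi_j(\om))\le C(1+b_j(\om))$.
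\end{enumerate}
Moreover, for each word $w$ we have $\rho(z^j_w,z^\infty_w)\to0$ and $\mathbf 1_{B_j}(w)\to\mathbf 1_{B_\infty}(w)$.
\end{theorem}

\begin{proof}
We may enlarge $\rho$ so that $Q$ is one of its polynomials $P_i$. Put $U_i=\sqrt{c_i}\,u_{P_i}$ for $i\ge1$, and
\[
U_0=\log\big(1+c-\log u_Q\big),\qquad c=\log\max_Xu_Q .
\]
On $X_t$, apply Lemma~\ref{lem:dirichlet} with $\chi(s)=e^{\eps s}$ and with $\chi(s)=\log(1+c-\eps s)$, where $\eps=\eps(t)$. It shows that Proposition~\ref{prop:tree} applies with
\[
E=\eps\Big(\deg Q+\frac12\sum_ic_i\deg P_i\max u_{P_i}^2\Big).
\]
By \eqref{eq:Lambda}, the product $E\log\Lambda_t$ is bounded independently of $t$.

Write $\kappa=\kappa_0e^{2\beta}$ with $\kappa_0>d^{k-1}$ and $\beta>0$. For a tree given by Proposition~\ref{prop:tree}, let $B$ be the set of words with $\|U(z_w)-U(z_{w^-})\|>e^{-\beta|w|}$. Then (1) and (2) hold with uniform constants.

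Let $m=\deg Q$. By \eqref{eq:skoda} and \eqref{eq:Lambda},
\[
\int\sum_{R_t^n(x)=z}u_Q(x)^{-1/(m\eps)}\,d\vol(z)\le C\Lambda_t^n\,\|Q_t\|^{-1/m}.
\]
Outside a set of roots of volume at most $1/4$, the integrand is at most $2^{n+3}$ times the right-hand side, for every $n\ge0$. For such roots and small $t$,
\begin{equation}\label{eq:far}
-\log u_Q(z_w)\le C(1+|w|)\qquad\text{for all }w .
\end{equation}
Thus the roots for which all these estimates hold have volume at least $1/2$.

By Lemma~\ref{lem:gauss}(3) and induction on $|w|$, a pointwise limit of trees whose roots tend to $\xg$ is a tree rooted at $\xg$. Since $X^{A^*}$ is compact, for each $n$ there is an open neighborhood $V_n$ of $\xg$ with the following property. Every tree rooted in $V_n$ is, on words of length at most $n$, within $\rho$-distance $1/n$ of a tree rooted at $\xg$.

Let $n_j$ be the largest $n\le j$ with $\vol(V_n\cap X_{t_j})>1/2$. By Lemma~\ref{lem:gauss}(1), $n_j\to\infty$. Choose a tree $(z^j_w)$ rooted in $V_{n_j}$ that satisfies our estimates. Let $B_j$ be its set of words, and let $(y^j_w)$ be a nearby tree rooted at $\xg$. Each $y^j_w$ takes finitely many values, so $z^\infty_w=\lim_jy^j_w$ defines a tree, and $\rho(z^j_w,z^\infty_w)\to0$. Define $B_\infty$ by $\mathbf 1_{B_\infty}=\lim_j\mathbf 1_{B_j}$.

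We have $u_Q(z^j_w)\to u_Q(z^\infty_w)>0$. Hence (1), (2), \eqref{eq:far}, and the bound $|U_0(z_w)-U_0(z_{w^-})|\le e^{-\beta|w|}$ off $B$, all pass to $j=\infty$.

Finally suppose $L=b_j(\om)<\infty$. By (2), the sequence $z^j_{\om|n}$ is Cauchy in the compact metric space $X_{t_j}$ or $Y$. Its limit satisfies $U_0(\pi_j(\om))\le U_0(z^j_{\om|L})+C$. Together with \eqref{eq:far} this gives (3).
\end{proof}

We have $R\circ\pi_j=\pi_j\circ\sigma$ wherever both sides are defined. Put $\pi_j(w)=z^j_w$ for finite words. For any word $\om$ of length at least $L$,
\begin{equation}\label{eq:approx}
b_j(\om)\le L\quad\Longrightarrow\quad\rho\big(\pi_j(\om),z^j_{\om|L}\big)\le Ce^{-\beta L}.
\end{equation}

\section{Gibbs measures on the shift}\label{sec:shift}

A regular weight read on a tree gives a potential on $\Sigma$. This potential may be discontinuous, but the words responsible for this are rare. We treat them as obstructions of small pressure, in the spirit of Climenhaga and Thompson \cite{CT}.

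\subsection{Statement}
Fix $M,C_0,\kappa\ge1$ and numbers $\eta_n\ge0$ with $\sum n\eta_n<\infty$. Put $\tau_L=\sum_{n>L}\eta_n$, so that $\sum\tau_L<\infty$. Let $\cK$ be the set of pairs $p=(\psi,B)$, where $\psi:A^*\to[-M,0]$ and $B$ is a set of non-empty words, such that
\[
\#(B\cap A^n)\le C_0\kappa^n,\qquad|\psi(w)-\psi(w^-)|\le\eta_{|w|}\quad\text{for non-empty }w\notin B .
\]
We give $\cK$ the topology of pointwise convergence of $\psi$ and $\mathbf 1_B$. When $b(\om)<\infty$ we put $\psi(\om)=\lim\psi(\om|n)$. Define
\[
W(w)=\exp\sum_{i=1}^{|w|}\psi(w_i\cdots w_{|w|}),\qquad Z_n=\sum_{|w|=n}W(w),\qquad\lambda(p)=\limsup_nZ_n^{1/n}.
\]
Let $G_n=W/Z_n$, a probability measure on $A^n$. Let $\hat G_n$ be the law of $w_i\cdots w_n$, where $w$ has law $G_n$ and $i$ is independent and uniform in $[1,n]$. It is a measure on the compact space $A^*\cup\Sigma$.

Ornstein's distance $\bar d(\nu,\nu')$ between invariant measures is the least probability of $\{\om_1\ne\om_1'\}$ under a $(\sigma\times\sigma)$-invariant measure with marginals $\nu$ and $\nu'$.

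\begin{theorem}\label{thm:shift}
The set $\{\lambda>\kappa\}$ is open in $\cK$, and $\lambda$ is continuous on it. For $p$ in this set there is a unique $\sigma$-invariant probability measure $\nu_p$ such that
\begin{equation}\label{eq:maximizer}
\int b\,d\nu_p<\infty\qquad\text{and}\qquad h(\nu_p)+\int\psi\,d\nu_p=\log\lambda(p).
\end{equation}
It is the limit of $\hat G_n$, and $p\mapsto\nu_p$ is continuous for $\bar d$. Locally in $p$ there are constants $C$ and $\theta<1$ such that, for all $n$ and $L$,
\begin{equation}\label{eq:tail}
\hat G_n(b>L)\le C\theta^L,\qquad\nu_p(b>L)\le C\theta^L .
\end{equation}
\end{theorem}

For the proof, fix $p_0\in\cK$ with $\lambda_0:=\lambda(p_0)>\kappa$.

\subsection{Clusters}
An interval of positions in a word is \emph{bad} if the corresponding subword lies in $B$. An \emph{$\ell$-cluster} is a word of length at least $2$ in which any two consecutive positions lie in a common bad interval of length greater than $\ell$. Put $\widehat W(w)=\max_{w=uv}W(u)W(v)$, where $u$ or $v$ may be empty.

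\begin{lemma}\label{lem:cluster}
The function $\lambda$ is upper semicontinuous at $p_0$. There are $\ell$, $C$ and $\lambda_1<\lambda_0$ such that, for all $p$ near $p_0$ and all $n$, the sum of $\widehat W$ over the $\ell$-clusters of length $n$ is at most $C\lambda_1^n$.
\end{lemma}

\begin{proof}
Let $T$ be a large integer. We write $o(1)$ for quantities that tend to $0$ as $T\to\infty$, uniformly in $n$ and $p$. Choose integers
\[
T\le\ell_0<N_0<\ell_1<\dots<N_{T-1}<\ell_T,
\]
each of $N_0,\dots,\ell_T$ being at least $T$ times the preceding one, such that $\tau_{\ell_0}\le1/T$ and $Z_{N_s}<(\lambda_0e^{1/T})^{N_s}$ at $p_0$ for all $s<T$. These finitely many inequalities persist in a neighborhood of $p_0$. We take $p$ there.

Let $w$ have length $n\ge\ell_T$, and put $b_i=b(w_i\cdots w_n)$. Choose $s=s(w)<T$ such that at most $n/T$ positions satisfy $\ell_s<b_i\le\ell_{s+1}$. Call $i$ \emph{long} if $b_i>\ell_{s+1}$. Say that $w$ has \emph{type} $(\alpha,\gamma)$ if there is a family of disjoint bad intervals, each of length greater than $\ell_{s+1}$, that covers at least $\alpha n$ positions and misses at most $\gamma n$ long positions. We claim that
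\begin{equation}\label{eq:type}
\sum_{w\text{ of type }(\alpha,\gamma)}\widehat W(w)\le T\,e^{o(1)n}\,\lambda_0^n\,(\kappa/\lambda_0)^{\alpha n}\,e^{M\gamma n}.
\end{equation}

The family has at most $n/\ell_{s+1}$ intervals. Cut each component of its complement into blocks of length $N_s$ and a remainder. The remainders contain at most $2n/T$ positions in all.

For a splitting $w=uv$, compare $\log(W(u)W(v))$ with $\sum\log W(\text{block})$, position by position. Positions outside the blocks contribute at most $0$ to the first sum. A position $i$ in a block contributes to each sum the value of $\psi$ on a subword starting at $i$. If $b_i\le\ell_s$ and both subwords have length at least $\ell_s$, these two values differ by at most $\tau_{\ell_s}\le1/T$. This leaves at most $(\gamma+4/T)n$ positions, and each of them costs at most $M$. Therefore
\[
\widehat W(w)\le e^{(M\gamma+o(1))n}\prod W(\text{block}).
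\]
There are at most $Te^{o(1)n}$ choices for $s$ and the endpoints of the intervals. Fix such a choice, covering $a\ge\alpha n$ positions. The intervals can be filled in at most $C_0^{n/T}\kappa^a$ ways, and the remainders in at most $D^{2n/T}$ ways. The sum of $\prod W(\text{block})$ over all fillings of the blocks is at most $(\lambda_0e^{1/T})^{n-a}$. This proves \eqref{eq:type}.

One family is always available. Take the longest bad interval starting at the first long position, then do the same with the first long position after that interval, and so on. This greedy family covers all long positions. So every word has type $(0,0)$, and $\lambda(p)\le\lambda_0e^{o(1)}$. This is upper semicontinuity.

Now let $\ell=\ell_T$, let $w$ be an $\ell$-cluster, and put $\alpha_0=\min\{1/4,\ \log(\lambda_0/\kappa)/(4M)\}$. If $w$ has at least $\alpha_0n$ long positions, the greedy family shows that it has type $(\alpha_0,0)$. Otherwise take a minimal cover of $[1,n]$ by bad intervals of length greater than $\ell$, ordered from left to right. The intervals of even rank are disjoint, and so are those of odd rank. One of these two families covers half of the positions, so $w$ has type $(1/2,\alpha_0)$. In both cases the bound \eqref{eq:type} is at most $T\lambda_1^n$, with $\lambda_1=e^{o(1)}\lambda_0(\kappa/\lambda_0)^{\alpha_0}$. Since $\alpha_0$ does not depend on $T$, we get $\lambda_1<\lambda_0$ for $T$ large.
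\end{proof}

\subsection{Gluing}
Say that a pair $(u,v)\in A^m\times A^n$ is \emph{$L$-linked} if some bad interval of $uv$ of length greater than $L$ meets both $u$ and $v$.

\begin{lemma}\label{lem:glue}
The function $\lambda$ is continuous at $p_0$. There are constants $C$, $C_L$ and $\theta<1$ such that the following hold for all $p$ near $p_0$ and all $m,n,L$.
\begin{enumerate}
\item $C^{-1}\le Z_n/\lambda(p)^n\le C$.
\item The $L$-linked pairs have mass at most $C\theta^L$, both for $G_{m+n}$ and for $G_m\otimes G_n$.
\item $G_m(E)\,G_n(E')\le C_L\,G_{m+n}(E\times E')+C\theta^L$ for all $E\subset A^m$ and $E'\subset A^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(u,v)$ is not $L$-linked, then
\begin{equation}\label{eq:unlinked}
K_L^{-1}\le\frac{W(uv)}{W(u)W(v)}\le K_L,\qquad K_L=\exp\Big(LM+\sum_i\tau_i\Big).
\end{equation}
Suppose that $(u,v)$ is $L$-linked, with $L\ge\ell$. Write $uv=u'cv'$, where $c$ is the maximal $\ell$-cluster containing the junction. Then $|c|>L$, and no bad interval of length greater than $\ell$ crosses an end of $c$. By \eqref{eq:unlinked}, both $W(uv)$ and $W(u)W(v)$ are at most $K_\ell^2W(u')\widehat W(c)W(v')$. Lemma~\ref{lem:cluster} gives
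\begin{equation}\label{eq:linked}
\sum_{(u,v)\ L\text{-linked}}\big(W(uv)+W(u)W(v)\big)\le C\sum_{\substack{i\le m,\ i'\le n\\ i+i'>L}}\lambda_1^{i+i'}Z_{m-i}Z_{n-i'} .
\end{equation}

Fix $\lambda_2\in(\lambda_1,\lambda_0)$ and put $\theta_0=\lambda_1/\lambda_2$. Fix $L_0\ge\ell$ with $C\sum_{i+i'>L_0}\theta_0^{i+i'}\le1/2$. For $\zeta\ge\lambda_2$, let $a_n=Z_n/\zeta^n$ and $a_n^*=\max_{i\le n}a_i$. Apply \eqref{eq:unlinked} and \eqref{eq:linked} at indices where the maxima are attained. We get $a_m^*a_n^*\le K_{L_0}a^*_{m+n}+\frac12a_m^*a_n^*$. So $a_n^*/(2K_{L_0})$ is supermultiplicative, and
\begin{equation}\label{eq:finite-size}
Z_n>2K_{L_0}\zeta^n\ \text{ for one }n\quad\Longrightarrow\quad\lambda(p)>\zeta .
\end{equation}
For $\lambda_2\le\zeta<\lambda_0$, the left-hand condition holds at $p_0$ and is open. Hence $\lambda$ is lower semicontinuous, and so continuous, at $p_0$.

We may now assume $\lambda(p)\ge\lambda_2$ and take $\zeta=\lambda(p)$. Then \eqref{eq:finite-size} gives $a_n\le2K_{L_0}$, which is the upper bound in (1).

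For the lower bound, put $y_n=\sum_{i\le n}\theta_0^ia_{n-i}$. By \eqref{eq:unlinked} and \eqref{eq:linked}, $a_{m+n}\le Cy_my_n$. For $1<x<1/\theta_0$, the sums $s_N=\sum_{m\le N}a_mx^m$ thus satisfy
\[
s_N\le s_n+\frac{Cy_nx^n}{1-\theta_0x}\,s_N .
\]
They tend to infinity with $N$, because $\limsup a_m^{1/m}=1$. Hence $Cy_nx^n\ge1-\theta_0x$, and letting $x\to1$ gives $y_n\ge(1-\theta_0)/C$. As $(a_n)$ is bounded, there are uniform constants $i_0$ and $c>0$ such that, for each $n$, $a_{n-i}\ge c$ for some $i\le i_0$. Finally $a_{n+1}\ge e^{-M}a_n$, since $Z_{n+1}\ge De^{-M}Z_n$ and $\lambda(p)\le D$. This proves (1).

Statement (2) follows from (1) and \eqref{eq:linked}, for any $\theta\in(\theta_0,1)$. Statement (3) follows from (1), (2) and \eqref{eq:unlinked}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:shift}}
Lemma~\ref{lem:glue} gives the assertions on $\lambda$. If $b(w_i\cdots w_n)>L\ge1$, then the splitting of $w$ after position $i$ is $L$-linked. This gives the first half of \eqref{eq:tail}.

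\smallskip
\noindent\emph{Existence.} Let $\nu$ be a cluster value of $\hat G_n$. It is an invariant measure on $\Sigma$. The set $\{b>L\}$ is open, so $\nu(b>L)\le C\theta^L$. Outside this set $|\psi(\om)-\psi(\om|L)|\le\tau_L$. Therefore $\int\psi\,d\hat G_n\to\int\psi\,d\nu$ along the subsequence. We have $\log Z_n=H(G_n)+n\int\psi\,d\hat G_n$, where $H$ is the Shannon entropy. By subadditivity and concavity of $H$, the upper limit of $H(G_n)/n$ along the subsequence is at most $h(\nu)$. So $h(\nu)+\int\psi\,d\nu\ge\log\lambda$.

Conversely, let $\nu$ be any invariant measure with $\int b\,d\nu<\infty$, and let $\nu^{(n)}$ be its marginal on $A^n$. By invariance,
\[
\Big|\int\log W\,d\nu^{(n)}-n\int\psi\,d\nu\Big|\le\sum_{L\ge1}\big(\tau_L+M\nu(b>L)\big)<\infty .
\]
Write $H(\cdot\,\|\,\cdot)$ for the relative entropy. Lemma~\ref{lem:glue}(1) then gives
\begin{equation}\label{eq:KL}
H(\nu^{(n)}\|G_n)+\big(H(\nu^{(n)})-nh(\nu)\big)=n\Big(\log\lambda-h(\nu)-\int\psi\,d\nu\Big)+O(1).
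\end{equation}
Both terms on the left are non-negative. Hence $h(\nu)+\int\psi\,d\nu\le\log\lambda$, and every cluster value of $\hat G_n$ satisfies \eqref{eq:maximizer}. Moreover, both terms are bounded for any $\nu$ satisfying \eqref{eq:maximizer}.

\smallskip
\noindent\emph{Uniqueness.} We show that such a $\nu$ is ergodic for every power $\sigma^e$. This is the domain wall argument of one-dimensional statistical mechanics.

Suppose it is not. Then there is a function $g$ of finitely many letters whose Birkhoff limit under $\sigma^e$ is not constant. Choose $a<a'$ and $c>0$ so that this limit is less than $a$ with probability greater than $c$, and greater than $a'$ with probability greater than $c$. Let $N$ be a multiple of $e$. Call a word of length $N$ \emph{low} if the average of those $g\circ\sigma^{ei}$ that it determines is less than $a$, and \emph{high} if this average is greater than $a'$. Let $E_i$ be the set of concatenations of $i$ low words, and $E'_i$ the set of concatenations of $i$ high words.

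Fix an integer $s$. For $N$ large, $E_i$ and $E_i'$ have $\nu^{(iN)}$-measure greater than $c$ for all $1\le i\le s$. For any $E\subset A^n$,
\[
\nu^{(n)}(E)\log\frac1{G_n(E)}\le H(\nu^{(n)}\|G_n)+\log2 .
\]
So these sets have $G_{iN}$-measure at least some $c'>0$ independent of $s$. Lemma~\ref{lem:glue}(3), with $L$ large and fixed, gives $G_{sN}(E_i\times E'_{s-i})\ge c''$ for $0<i<s$, with $c''>0$ independent of $s$. These $s-1$ sets are disjoint, which is absurd for $s$ large.

The measures satisfying \eqref{eq:maximizer} form a convex set of ergodic measures. So there is exactly one, and $\hat G_n$ converges to it.

\smallskip
\noindent\emph{Continuity.} We first check that $\nu_p$ is weak Bernoulli, by a classical argument (compare \cite{Bra}). Consider its two-sided extension. By \eqref{eq:KL}, the mutual information $\lim_n\big(2H(\nu_p^{(n)})-H(\nu_p^{(2n)})\big)$ between past and future is finite. The Pinsker algebra is the tail of both the past and the future. Its finite partitions thus have bounded entropy, so it has an atom. It is then trivial, because all powers of $\sigma$ are ergodic. Finite information also implies that the joint law of past and future has a density with respect to the product law. By the reversed martingale theorem, the corresponding density for the past and $(\om_i)_{i\ge n}$ tends to $1$ in $L^1$. This is the weak Bernoulli property.

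By the theorem of Friedman and Ornstein (see \cite[Chapter~IV]{Sh}), a weak Bernoulli measure $\nu$ is finitely determined: if ergodic measures $\nu_i$ tend weakly to $\nu$ and $h(\nu_i)\to h(\nu)$, then $\bar d(\nu_i,\nu)\to0$.

Let $p_i=(\psi_i,B_i)\to p$, and let $\nu$ be the weak limit of $\nu_{p_i}$ along a subsequence. The sets $B_i$ and $B$ eventually agree on words of any bounded length. So \eqref{eq:tail} passes to $\nu$, and $\int\psi_i\,d\nu_{p_i}\to\int\psi\,d\nu$. Hence $h(\nu_{p_i})\to\log\lambda(p)-\int\psi\,d\nu$. This limit is at most $h(\nu)$ by upper semicontinuity of entropy, and at least $h(\nu)$ by \eqref{eq:KL}. Thus $\nu=\nu_p$ and the entropies converge, so $\bar d(\nu_{p_i},\nu_p)\to0$.\qed

\section{Degeneration of equilibrium states}\label{sec:equil}

Let $\Phi$ be a regular weight satisfying \eqref{eq:gap}. After adding a constant to $\Phi$, we may assume that
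\[
\max_{X_0}\Phi<0\qquad\text{and}\qquad\cP_0(\Phi)>\log\kappa\quad\text{for some }\kappa>d^{k-1}.
\]
Then $\Phi<0$ on $X_t$ for small $t$. Apply Theorem~\ref{thm:trees} with a gauge $\rho$ so large that $\Phi$ satisfies the regularity inequality for $\rho$ and is uniformly continuous for $\rho$.

Put $\psi_j(w)=\Phi(z^j_w)$. The pairs $p_j=(\psi_j,B_j)$ belong to a single class $\cK$, with $\eta_n=Cn^{-q}$, and $p_j\to p_\infty$. By definition, $\log\lambda(p_\infty)=\cP_0(\Phi)$. Theorem~\ref{thm:shift} provides measures $\nu_j=\nu_{p_j}$ that satisfy \eqref{eq:tail} uniformly in $j$, and
\begin{equation}\label{eq:conv}
\log\lambda(p_j)\to\cP_0(\Phi),\qquad\bar d(\nu_j,\nu_\infty)\to0 .
\end{equation}

\subsection{The complex fibers}
We use the following known facts about an endomorphism $f$ of $\PP^k_\C$ of degree $d$, with measure of maximal entropy $\mu_f$.
\begin{itemize}
\item If $z$ is not in the forward orbit of the critical set, then $D^{-n}(f^n)^*\delta_z\to\mu_f$ \cite{BD2}.
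\item An ergodic measure of entropy greater than $(k-1)\log d$ is carried by $\supp\mu_f$ \cite{Di}. All its Lyapunov exponents are positive, see \cite{dT} and \cite[Theorem~C]{Du3}.
\item If an ergodic measure has positive exponents, then along almost every backward orbit $(x_{-n})_{n\ge0}$ the inverse branches of the $f^n$ are defined and uniformly Lipschitz on a common ball around $x_0$. See \cite{BD1,BDM} and \cite[\S3.3]{Du2}.
\end{itemize}

\begin{proposition}\label{prop:fiber}
For finite $j$ we have $\cP_{t_j}(\Phi)=\log\lambda(p_j)$, and $(\pi_j)_*\nu_j$ is the only equilibrium state on $X_{t_j}$.
\end{proposition}

\begin{proof}
Drop the index $j$, and write $f=R_t$ and $z=z_\emptyset$. We first claim that
\begin{equation}\label{eq:faithful}
\pi(a\om)\neq\pi(a'\om)\quad\text{if }a\ne a'\text{ and }b(a\om),\,b(a'\om)<\infty .
\end{equation}
Indeed, a common value would be a limit of pairs of distinct points with the same image under $f$. It would thus be critical. This contradicts Theorem~\ref{thm:trees}(3), since $J$ divides $Q$.

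So, given $\sigma\om$, the letter $\om_1$ and the point $\pi\om$ determine each other. In terms of conditional entropies under $\nu$,
\[
h(\nu)=H(\om_1\,|\,\sigma\om)=H(\pi\om\,|\,\sigma\om)\le H(\pi\om\,|\,f\pi\om)\le h(\pi_*\nu).
\]
Hence $h(\pi_*\nu)+\int\Phi\,d\pi_*\nu\ge\log\lambda$.

Next we show that $h(m)+\int\Phi\,dm\le\log\lambda$ for every ergodic $m$. This is clear if $h(m)\le(k-1)\log d$, so assume the contrary. Fix $\delta>0$, and let $\mathcal B_n(x,\xi)$ denote the Bowen ball. By the theorems of Brin--Katok \cite{BK} and Birkhoff, there are $\xi>0$, $n_0$ and a set $S$ with $m(S)>3/4$, such that for $x\in S$ and $n\ge n_0$,
\[
m(\mathcal B_n(x,2\xi))\le e^{-n(h(m)-\delta)},\qquad\sum_{i<n}\Phi(f^ix)\ge n\Big(\int\Phi\,dm-\delta\Big).
\]
We may assume that $\Phi$ varies by less than $\delta$ on balls of radius $\xi$.

Choose $\xi'>0$ such that, for a set of backward orbits of measure greater than $3/4$, all the inverse branches are defined on the ball of radius $\xi'$ around $x_0$ and have images of diameter less than $\xi$. Choose $N$ such that $f^{-N}(z)$ meets every ball of radius $\xi'$ centered on $\supp\mu_f$. For each $n\ge n_0$, a subset of $S$ of measure at least $1/2$ is then covered by the balls $\mathcal B_n(y,\xi)$ with $y\in f^{-n-N}(z)$. So at least $\frac12e^{n(h(m)-\delta)}$ of these balls meet $S$, and
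\[
Z_{n+N}\ge\tfrac12\,e^{-MN}\exp\Big(n\Big(h(m)+\int\Phi\,dm-3\delta\Big)\Big).
\]
This proves the inequality. Thus $\cP_t(\Phi)=\log\lambda$, and $\pi_*\nu$ is an equilibrium state.

Finally, let $m$ be any equilibrium state, and let $g$ be a function on $X_t$ that is Lipschitz for $\rho$. After enlarging $M$ and $\eta_n$, the above applies to $\Phi+sg$ for small real $s$, with the same tree. It gives equilibrium states $m_s$ with $m_0=\pi_*\nu$. By Theorem~\ref{thm:shift} and \eqref{eq:approx}, $\int g\,dm_s$ is continuous at $s=0$. Adding the variational inequalities for $m$ and $m_s$ gives $s\int g\,dm_s\ge s\int g\,dm$. Letting $s\to0$ from both sides, we get $\int g\,dm=\int g\,dm_0$. Lipschitz functions are dense, so $m=m_0$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For regular weights, convergence of the pressure and uniqueness for small $t$ follow from \eqref{eq:conv} and Proposition~\ref{prop:fiber}. The functions $\cP_t$ and $\cP_0$ are $1$-Lipschitz for the uniform norm. So \eqref{eq:gap} is an open condition, and convergence of the pressure extends to continuous weights by density.

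The measure in (1) is $(\pi_\infty)_*\hat G_n$, computed for $p_\infty$. By \eqref{eq:tail} and \eqref{eq:approx}, it converges to $\mu_{0,\Phi}:=(\pi_\infty)_*\nu_\infty$. This measure is invariant and carried by $Y$. Being the limit in (1), it does not depend on our choices.

Take a joining of $\nu_j$ and $\nu_\infty$ that realizes $\bar d$, and let $m_j$ be its image under $\pi_j\times\pi_\infty$. It is an invariant measure with marginals $\mu_{t_j,\Phi}$ and $\mu_{0,\Phi}$. By \eqref{eq:approx} and \eqref{eq:tail}, for every $L$,
\begin{equation}\label{eq:join}
\int\rho\,dm_j\le\max_{|w|=L}\rho(z^j_w,z^\infty_w)+C\big(e^{-\beta L}+\theta^L+L\,\bar d(\nu_j,\nu_\infty)\big).
\end{equation}
Hence $\int\rho\,dm_j\to0$. Any given continuous function is uniformly continuous for $\rho$ if $\rho$ is large enough, so (2) follows.

Now fix $\rho$. By \eqref{eq:join}, the infimum of $\int\rho\,dm$ over the invariant measures $m$ with marginals $\mu_{t,\Phi}$ and $\mu_{0,\Phi}$ tends to $0$ with $t$. Choose $m_t$ within $|t|$ of this infimum. Then (3) follows from (2) and Lemma~\ref{lem:diag}.
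\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We show more generally that, for every form $P$ over $\cA$ that is non-zero over $K$,
\[
\int\log u_P\,d\mu_{t,\Phi}\longrightarrow\int\log u_P\,d\mu_{0,\Phi}>-\infty .
\]
Take $Q=PJ$ in Theorem~\ref{thm:trees}. As $u_J$ is bounded, $-\log u_P\circ\pi_j\le C(1+b_j)$. By \eqref{eq:tail}, the function $\log u_P$ has exponential tails for $\mu_{t_j,\Phi}$ and $\mu_{0,\Phi}$, uniformly in $j$. The claim follows by applying weak convergence to $\max\{\log u_P,-T\}$ and letting $T\to\infty$.

Take $P=J$ and use \eqref{eq:jac}, where $\log u_F$ is continuous. We get $\eps(t)\Lyap(R_t,\Phi)\to\Lyap(\cR,\Phi)$.
\end{proof}

\subsection{The range of weights is optimal}\label{sec:sharp}
Let $R_t=[z_0^d:\cdots:z_k^d]$ for all $t$. Let $c\ge\log d$, and put
\[
g=1-\frac{u_{z_0}}{\max_iu_{z_i}},\qquad\Phi=(c+\operatorname{Re}t)\,g .
\]
The weight $\Phi$ is regular. On $X_0$ its minimum is $0$ and its maximum is $c$. The Gauss point is totally invariant and $g(\xg)=0$, so $\cP_0(\Phi)=k\log d$.

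Each ergodic measure of $R_t$ lives on a torus
\[
T_I=\{|z_i|=1\text{ for }i\in I,\ z_i=0\text{ for }i\notin I\}.
\]
On $T_I$, the Haar measure is the unique measure of maximal entropy $(\#I-1)\log d$. The function $g$ equals $0$ on $T_I$ if $0\in I$, and equals $1$ otherwise. Therefore
\[
\cP_t(\Phi)=\max\{k\log d,\ (k-1)\log d+c+\operatorname{Re}t\}.
\]
If $c>\log d$, this does not tend to $\cP_0(\Phi)$. If $c=\log d$, the two sides of \eqref{eq:gap} are equal. In that case the equilibrium state is unique when $\operatorname{Re}t\ne0$. The integral of $g$ against it is $0$ for $\operatorname{Re}t<0$ and $1$ for $\operatorname{Re}t>0$. So the equilibrium states have no limit.

\section{Semi-conjugacies}\label{sec:factor}

For a constant weight, \S\ref{sec:equil} exhibits $\mu_t$ and $\mu_\cR$ as nearby factors of $\numax$. To obtain a map from one to the other, we perturb the complex coding into an isomorphism. The Bernoulli property of $\mu_t$ is due to Heicklen and Hoffman \cite{HH} for $k=1$, and to Briend \cite{Bri} in general. The density statement that we need is a form of the isomorphism theorem of Hoffman and Rudolph \cite{HR}. We give a direct proof.

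\subsection{Perturbing a coding}
Let $f$ be a continuous self-map of a compact metric space $(Z,\rho)$, preserving a probability measure $\mu$. We call this system \emph{uniform} if almost every point has exactly $D$ preimages and
\[
\mu=\int\frac1D\sum_{f(x)=y}\delta_x\ d\mu(y).
\]
The shift $(\Sigma,\sigma,\numax)$ is uniform. A factor map between uniform systems is \emph{faithful} if it is injective on the set of preimages of almost every point. Compositions of faithful maps are faithful.

We shall use the following consequence of Lusin's theorem. If random variables with a common law converge in measure, then so do their images under any Borel map to a compact metric space.

\begin{lemma}\label{lem:inverse}
Let $\pi:\Sigma\to Z$ be faithful. Then there are faithful maps $\phi:Z\to\Sigma$ for which $\int\rho(\pi\phi(x),x)\,d\mu$ is arbitrarily small.
\end{lemma}

\begin{proof}
The measure $\mu$ is ergodic and has no atom. After removing a completely invariant null set from $\Sigma$, the map $w\mapsto\pi(w\om)$ is a bijection from $A^n$ to $f^{-n}(\pi\om)$, for all $\om$ and $n$.

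Fix $\delta>0$. Choose $N$ and a map $\pi':\Sigma\to Z$, depending only on the first $N$ letters, such that $e=\rho(\pi,\pi')$ has integral less than $\delta$. Choose a Borel set $S\subset Z$ with $0<\mu(S)<\delta/N$. For almost every $x$, let $n(x)\ge1$ be the first positive time at which the orbit of $x$ visits $S$, and let $y(x)=f^{n(x)}(x)$.

For $\om\in\pi^{-1}(S)$, put
\[
\tilde e(\om)=\sum_{w:\ n(\pi(w\om))=|w|}D^{-|w|}\,e(w\om).
\]
Decomposing $\Sigma$ according to the first visit to $\pi^{-1}(S)$ shows that $\int_{\pi^{-1}(S)}\tilde e\,d\numax=\int e\,d\numax$. By measurable selection, there is a section $s:S\to\Sigma$ of $\pi$, defined almost everywhere, such that $\tilde e(s(y))$ is at most the conditional mean of $\tilde e$ given $\pi=y$.

Almost every $x$ can be written as $x=\pi(w_x\,s(y(x)))$ for a unique word $w_x$ of length $n(x)$. Since the system is uniform,
\[
\int e\big(w_x\,s(y(x))\big)\,d\mu(x)=\int_S\tilde e(s(y))\,d\mu(y)<\delta .
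\]
Label $x$ by the first letter of $w_x$, and let $\phi(x)$ be the sequence of labels along its orbit. The preimages of a point $x'$ carry the words $a$ if $x'\in S$, and the words $aw_{x'}$ if $x'\notin S$, where $a$ runs over $A$. So the label of $x$ is uniformly distributed and independent of $f(x)$. Thus $\phi$ is a faithful factor map onto $\numax$. Moreover $\phi(x)$ begins with $w_x$.

If $n(x)\ge N$, then $\pi'$ takes the same value at $\phi(x)$ and at $w_x\,s(y(x))$. Therefore
\[
\rho(\pi\phi(x),x)\le e(\phi(x))+e\big(w_x\,s(y(x))\big).
\]
The set $\{n(x)<N\}$ has measure less than $\delta$. The integral in the statement is thus at most $(2+\operatorname{diam}Z)\delta$.
\end{proof}

\begin{lemma}\label{lem:iso}
Every faithful map $\Sigma\to Z$ is a limit in measure of isomorphisms.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the set of faithful maps $\Sigma\to Z$, with the distance $\int\rho\,d\numax$. It is complete. Indeed, a limit $\pi$ of maps $\pi_i\in\mathcal E$ is a factor map. Let $\chi:Z\to A$ be a labelling as in the previous proof. Then $\chi\pi_i\to\chi\pi$ in measure. So the letters $\chi\pi(a\om)$, $a\in A$, are almost surely distinct, and $\pi$ is faithful.

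Let $\mathcal E_\delta$ be the set of $\pi\in\mathcal E$ for which some Borel map $\chi:Z\to A$ satisfies $\numax(\chi\pi(\om)\ne\om_1)<\delta$. It is open. We claim that it is dense.

Given $\pi\in\mathcal E$ and $\delta'>0$, Lemma~\ref{lem:inverse} gives a faithful $\phi$ with $\int\rho(\pi\phi(x),x)\,d\mu<\delta'$. Apply the same lemma to $\phi\pi:\Sigma\to\Sigma$. It gives faithful maps $\phi_i:\Sigma\to\Sigma$ with $\phi\pi\phi_i\to\mathrm{id}$ in measure. Put $\pi_i=\pi\phi_i$. Since $\phi\pi_i\to\mathrm{id}$, we have $\pi_i\in\mathcal E_\delta$ for large $i$, and also $\pi\phi\pi_i\to\pi$. The distance from $\pi\phi\pi_i$ to $\pi_i$ is less than $\delta'$. This proves the claim.

By Baire's theorem, $\bigcap_n\mathcal E_{1/n}$ is dense. For $\pi$ in this intersection, $\om_1$ is almost surely a function of $\pi(\om)$. By equivariance so is every $\om_i$, and $\pi$ is an isomorphism.
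\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
Apply \S\ref{sec:equil} to a constant weight. Then $\nu_j=\numax$ for all $j$, finite or not. So $\pi_j$ and $\pi_\infty$ are factor maps from $\numax$ to $\mu_{t_j}$ and to $\mu_\cR$. By \eqref{eq:join}, $\int\rho(\pi_j,\pi_\infty)\,d\numax\to0$.

The measure $\mu_t$ does not charge the critical values and satisfies $R_t^*\mu_t=D\mu_t$. So $(X_t,R_t,\mu_t)$ is uniform. By \eqref{eq:faithful}, $\pi_j$ is faithful. Lemma~\ref{lem:iso} gives isomorphisms $\pi_j'$ with $\int\rho(\pi'_j,\pi_\infty)\,d\numax\to0$. Then $h_j=\pi_\infty\circ(\pi'_j)^{-1}$ is a factor map from $\mu_{t_j}$ to $\mu_\cR$, with values in $Y$, and $\int\rho(x,h_j(x))\,d\mu_{t_j}\to0$.

The sequence $(t_j)$ was arbitrary. So factor maps $h:X_t\to Y$ exist for all small $t$, and the infimum over them of $\int\rho(x,h(x))\,d\mu_t$ tends to $0$. Choose $h_t$ within $|t|$ of this infimum. Lemma~\ref{lem:diag}, applied to $(\mathrm{id},h_t)_*\mu_t$, gives the first part of the theorem.

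The conditional measures of $\mu_\cR$ on the fibers of $\cR$ are the measures $D^{-1}\cR^*\delta_y$. If some $h_t$ is an isomorphism, they have $D$ atoms, so $\deg=1$ almost everywhere.

Conversely, if $\deg=1$ almost everywhere, then $(Y,\cR,\mu_\cR)$ is uniform. By continuity of $y\mapsto\cR^*\delta_y$, we have $\sum_a\delta_{\pi_\infty(a\om)}=\cR^*\delta_{\pi_\infty(\om)}$ almost surely. Hence $\pi_\infty$ is faithful. By Lemma~\ref{lem:iso} it too can be approximated by isomorphisms, and the argument above produces isomorphisms $h_t$.\qed

\subsection{Degenerating sequences}
Let $\eps_j\in(0,1]$ tend to $0$. Let $\cA^\eps$ be the Banach ring of complex sequences $(a_j)$ with $\sup_j|a_j|^{\eps_j}<\infty$. Its spectrum is the space of ultrafilters on $\N$. The residue field $K$ at a non-principal ultrafilter $\mathfrak u$ is a quotient of $\cA^\eps$. It is non-Archimedean, non-trivially valued and spherically complete \cite{FG}. The analytic projective space $X$ over $\cA^\eps$ is compact. Its fiber over $j$ is $\PP^k_\C$, and its fiber over $\mathfrak u$ is $\PP^{k,\mathrm{an}}_K$.

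Let $(f_j)$ be a sequence of endomorphisms of $\PP^k_\C$ of degree $d$. Assume that it has homogeneous lifts whose coefficients lie in $\cA^\eps$ and whose resultant is a unit of $\cA^\eps$. Any sequence has this property if $\eps_j$ tends to $0$ fast enough. Let $\cR$ be the induced endomorphism over $K$.

\begin{theorem}\label{thm:seq}
Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} hold for $(f_j)$. Limits are taken along $\mathfrak u$, the fiber over $\mathfrak u$ replaces $X_0$, and $1/\eps_j$ replaces $\log|t|^{-1}/|\log r|$.
\end{theorem}

\begin{proof}
Replace $\cA$ by $\cA^\eps$ and $\eps(t)$ by $\eps_j$. Section~\ref{sec:hybrid} used only the following facts, all of which still hold. The space $X$ is compact, and the functions $u_P$ are continuous and separate its points. The resultant is a unit. The image of $\cA$ is dense in $K$, which is spherically complete, non-trivially valued and of characteristic zero. Finally $\eps\to0$ and $\|P\|^\eps\to u_P(\xg)$. The later proofs use $X$ only through \S\ref{sec:hybrid}, and from \S\ref{sec:degtrees} on they were carried out along an ultrafilter.
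\end{proof}

\section{Questions}

We defined $\mu_{0,\Phi}$ through weighted preimages of the Gauss point. We have not characterized it by a variational principle on $X_0$.

\begin{qst}
Is $\mu_{0,\Phi}$ the unique maximizer of $h(m)+\int(\Phi+\log\deg)\,dm$ among the $\cR$-invariant probability measures that charge no hypersurface?
\end{qst}

When $\Phi$ is not constant, Theorem~\ref{thm:B} gives joinings rather than maps. A factor map can only exist if $h(\mu_{t,\Phi})\ge h(\mu_{0,\Phi})$.

\begin{qst}
For which non-constant weights can the measures $m_t$ be chosen to be carried by graphs, as in Theorem~\ref{thm:A}?
\end{qst}

\end{document}
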